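\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\rd}{\mathrm{d}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
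\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{The quantum McKay correspondence from Liouville's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brini and Ma proved the integral and the all-genus forms of the $\C^\times$-equivariant Crepant Transformation Conjecture for $[\C^2/G]$, with $G$ binary dihedral. We give a shorter proof, which uses no mirror and applies to every finite $G<\mathrm{SL}(2;\C)$ without case distinctions. An energy estimate on the Weyl alcove shows that the connection matrix, divided by its predicted value, is a bounded entire function of the equivariant parameter.
\end{abstract}
\maketitle

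\section{Introduction}

\subsection{Kleinian singularities and Gromov--Witten theory}
Let $G<\mathrm{SL}(2;\C)$ be finite and non-trivial. Put $\cX=[\C^2/G]$, let $Y$ be the minimal resolution of $\C^2/G$, and let $\C^\times$ act on both through scalar multiplication on $\C^2$. The Crepant Transformation Conjecture compares the equivariant Gromov--Witten theories of $\cX$ and $Y$ at several levels. The quantum cohomologies should agree after analytic continuation \cite{BGr,BG}. Givental's Lagrangian cones should be related by a symplectic map $\U$ \cite{CIT}, and $\U$ should come from an isomorphism of $K$-groups \cite{Ir1,Ir2}. Finally, the quantisation of $\U$ should relate the potentials in all genera.

In type A the geometry is toric, and these statements are proved in \cite{CCIT,BCR}. In type D, Hu \cite{Hu1} compared the quantum cohomologies, and Brini and Ma \cite{BM} recently proved the other statements. They start from Hu's theorem and the Landau--Ginzburg mirror of \cite{BMS}. They compute the periods of the mirror at both limit points, using connection formulas for Lauricella functions, and compare the result entry by entry with a matrix read off from the classification of $G$-clusters. Fang and Lan \cite{FL} give another treatment of the resolution side, with the same mirror. In type E, Li and Perroni \cite{LP} have identified the two algebras at the orbifold point.

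\subsection{Main results}
For binary dihedral $G$, the three statements below are Theorems A, B and C of \cite{BM}. We write $\HH_\cZ$ for Givental's symplectic space of $\cZ\in\{\cX,Y\}$, $\LL_\cZ$ for its cone, and $\mathsf Z_\cZ$ for its total descendent potential.

\begin{mainthm}[Integral correspondence, = Theorems \ref{thm:connection} and \ref{thm:genus0}]\label{thm:A}
Let $\U\colon\HH_\cX\to\HH_Y$ be the map which the equivariant derived McKay correspondence induces through Iritani's $\widehat\Gamma$-framings. It is a $\C[\![z^{-1}]\!]$-linear symplectic isomorphism, given by \eqref{eq:U}, and $\U(\LL_\cX)=\LL_Y$ after analytic continuation.
\end{mainthm}

\begin{mainthm}[Higher-genus correspondence, = Theorem \ref{thm:allgenus}]\label{thm:B}
Under the same continuation, $\mathsf Z_Y=\widehat{\U}\,\mathsf Z_\cX$. Thus the descendent potentials correspond in every genus under the triangular change of variables defined by $\U$.
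\end{mainthm}

\begin{mainthm}[GW/DT correspondence, = Corollary \ref{cor:gwdt}]\label{thm:C}
In type $\mathrm D_l$, the threefold $\cX_3=\cX\times\C$ with its Calabi--Yau torus action satisfies $\mathrm{DT}_{\cX_3}=M(-q)^{l+1}(\mathrm{GW}'_{\cX_3})^2$ up to classical terms.
\end{mainthm}

The proof of Theorem \ref{thm:A} has three steps.
\begin{enumerate}
\item Over the Weyl alcove the quantum cohomology of $Y$ is real and its pairing is positive definite. The canonical coordinates identify $\R\times(\text{alcove})$ with $\R^{l+1}$.
\item The flat section attached to the $v$-th simple sheaf at the origin of $\cX$ vanishes on the $v$-th face of the alcove. Positivity turns this into a sharp bound, valid for the equivariant parameter in a half-plane.
\item At the point where all canonical coordinates vanish, this bound and symplecticity allow us to apply Liouville's theorem. The resulting identity shows that this point is the orbifold point.
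\end{enumerate}
The only connection formula needed is Gauss's. We import the Bryan--Gholampour formula for the quantum product of $Y$, the derived McKay correspondence, and general theorems of Givental, Teleman and Tseng, all stated in Section \ref{sec:prelim}. We use no result of \cite{BM}, \cite{BMS} or \cite{Hu1}. Hu's theorem is reproved along the way, together with its analogue in type E, of which we know no earlier proof.

Several of the ideas have a history. The differential system and its behaviour along root hyperplanes appear in the work of Couwenberg, Heckman and Looijenga on hyperbolic structures; see \cite{HL}. Central charges which vanish on the faces of an alcove are the theme of \cite{ABM}. The characterisation of flat sections by their growth goes back to Dubrovin \cite{Du}, and Proposition \ref{prop:estimate} is an equivariant analogue of Gamma conjecture II \cite{GGI}. Okounkov and Pandharipande \cite{OP} solved a related connection problem by controlling poles and growth in the equivariant parameters, and Iritani \cite{Ir2} explained how $K$-theory locates the orbifold point. Limits which retain a single K\"ahler parameter are used in \cite{BM,FL}. In higher genus we carry out a plan suggested by Hu \cite{Hu2}; Lemma \ref{lem:vanishing} proves the vanishing conjecture made there. The deduction of Theorem \ref{thm:C} from Theorem \ref{thm:B} is that of \cite{BM}.

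\subsection{Organisation}
Section \ref{sec:prelim} fixes conventions, which agree with those of \cite{BM}. Sections \ref{sec:alcove}, \ref{sec:simple} and \ref{sec:integral} carry out the three steps above. Section \ref{sec:higher} proves Theorem \ref{thm:B}, and Section \ref{sec:gwdt} proves Theorem \ref{thm:C}.

\section{Preliminaries}\label{sec:prelim}

All objects below are homogeneous in the equivariant parameter $\nu$ and the loop variable $z$. We therefore set $\nu=1$ and put
\[
k=-\nu/z,\qquad \sq=\re^{-2\pi\ri k}.
\]
The symbol $\sq$ also denotes the character of weight $\nu$. Cohomology and $K$-theory of $\cX$ and $Y$ are equivariant. Pairings are bilinear, and ${}^*$ is the adjoint for them.

\subsection{Classical McKay correspondence}
Let $\rho_0,\dots,\rho_l$ be the irreducible representations of $G$, with $\rho_0$ trivial, characters $\chi_v$ and dimensions $d_v$. Let $A$ be the adjacency matrix of the McKay graph, a connected affine Dynkin diagram. Write $\re^{\pm2\pi\ri f_g}$, with $0\le f_g\le\frac12$, for the eigenvalues of $g\in G$, and $C(g)$ for its centraliser. The eigenvalues of $A$ are the numbers $2\cos2\pi f_g$.

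Let $E_1,\dots,E_l\subset Y$ be the exceptional curves and $\cR_0=\cO_Y,\cR_1,\dots,\cR_l$ the tautological bundles, so that $\deg\cR_v|_{E_w}=\delta_{vw}$ \cite{GSV}. The derived McKay equivalence \cite[Thm.~1.4]{KV} is $\C^\times$-equivariant. It gives an isomorphism
\[
\U_K\colon K(\cX)\to K(Y),\qquad [\cO\otimes\rho_v]\mapsto[\cR_v],
\]
which preserves the Euler pairing $\chi$. Put $\Sigma_v=\U_K[\cO_0\otimes\rho_v]$, where $\cO_0$ is the skyscraper sheaf at the origin. By \cite[Thm.~2.3]{KV}, up to powers of $\sq$,
\begin{equation}\label{eq:KV}
\Sigma_v=-[\cO_{E_v}(-1)]\quad(v\ge1),\qquad \Sigma_0=[\cO_Y]-\big[\cO_Y\big(-\textstyle\sum_{v\ge1}d_vE_v\big)\big].
\end{equation}

\subsection{Equivariant cohomology}
The Chen--Ruan cohomology $H(\cX)$ has a basis $\one_g$ indexed by conjugacy classes. The pairing $(\one_g,\one_h)$ is $1/|C(g)|$ if $h$ is conjugate to $g^{-1}$, and zero otherwise. At $\nu=1$ the ring is the centre of $\C[G]$. Its normalised idempotents form the orthonormal basis
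\[
e_v=\sum_{[g]}\overline{\chi_v(g)}\,\one_g .
\]

The space $H(Y)$ has the basis $\one,[E_1],\dots,[E_l]$, with $(\one,\one)=1/|G|$ and $(\one,[E_v])=0$. The vectors
\[
\alpha_v=-\ri\,[E_v]\qquad(1\le v\le l)
\]
have the Cartan matrix as Gram matrix. We regard them as the simple roots of an ADE root system, with Weyl group $W$ and highest root $\theta=\sum_{v\ge1} d_v\alpha_v$, and we put $\alpha_0=-\theta$.

Define $\phi_v$ in the span of the $[E_w]$ by $\int_{E_w}\phi_v=\delta_{vw}$. Then $c_1(\cR_v)=\phi_v$, because a power of $\det\cR_v$ is equivariantly trivial off the exceptional locus. We write $\tau=\tau_0\one+\sum\tau_v\phi_v$ and $Q_v=\re^{\tau_v}=\re^{\ri(\alpha_v,\tau)}$. The orbifold point and the linear change of variables of \cite{BG} are
\[
\tau_*=\frac{2\pi\ri}{|G|}\sum_{v\ge1}d_v\phi_v,\qquad
\U_0\one=\one,\qquad
\U_0\one_g=\frac{2\ri\sin\pi f_g}{|C(g)|}\sum_{v\ge1}\chi_v(g)\phi_v\quad(g\ne1).
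\]

\subsection{Quantum cohomology and Givental's cone}
In this notation \cite[Thm.~1]{BG} says that, for $a,b\perp\one$, the quantum product of $Y$ is
\begin{equation}\label{eq:product}
a\star_\tau b=|G|\,(a,b)\,\one+\sum_{\beta>0}\cot\frac{(\beta,\tau)}2\;(\beta,a)(\beta,b)\,\beta ,
\end{equation}
where $\beta$ runs over the positive roots. It is $W$-equivariant. Its poles lie on the \emph{walls} $(\beta,\tau)\in2\pi\Z$.

An $H(\cZ)$-valued function $F(t)$ is \emph{flat} if $\rd F=k\,\rd t\star F$. The pairing of a flat section for $k$ with one for $-k$ is constant. The two-point descendents define a fundamental solution $S_\cZ(t,k)$ with the standard properties
\begin{equation}\label{eq:S}
\begin{gathered}
S_\cZ(t,-k)^*S_\cZ(t,k)=1,\qquad S_\cZ(t,0)=1,\qquad S_\cZ(t,k)\one=\one+kt+O(k^2),\\
S_\cX(0,k)=1,\qquad S_Y(\tau,k)=P(Q,k)\,\re^{k\tau\cup},
\end{gathered}
\end{equation}
where $P$ is a power series in $Q$ with $P(0,k)=1$. By localisation the operators $\phi_v\cup$ have rational eigenvalues. Frobenius' method therefore shows that $P$ converges for $|Q_v|<1$ and is meromorphic in $k$, with poles only at non-zero rational numbers. So $S_Y$ is single-valued on the convex tube
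\[
\cT=\{\RE\tau_v<0\text{ for }1\le v\le l\}.
\]
\emph{Analytic continuation to $\tau_*$ always means continuation inside $\cT$.} The path used in \cite{BM} is of this kind.

The cone $\LL_\cZ\subset\HH_\cZ=H(\cZ)(\!(z^{-1})\!)$ is the union over $t$ of the spaces $zS_\cZ(t)^{-1}H(\cZ)[z]$. Here, as usual, $S_\cZ$ and $\U$ act on $\HH_\cZ$ after the substitution $z\mapsto-z$.

\subsection{Integral structures}
For a bundle $V$ on $Y$ with Chern roots $x_j$, let $\Ch V=\sum_j\re^{-2\pi\ri kx_j}$. With $\delta_1,\delta_2$ the Chern roots of $TY$, so that $\delta_1+\delta_2=2$, put
\[
\widehat\Gamma_Y=\Gamma(1-k\delta_1)\Gamma(1-k\delta_2),\qquad \Gamma_g=-k\,\Gamma(f_g-k)\Gamma(1-f_g-k).
\]
In particular $\Gamma_1=\Gamma(1-k)^2$. Up to a scalar common to $\cX$ and $Y$, Iritani's framings are the $\Z[\sq^{\pm1}]$-linear maps
\[
\Psi_Y(V)=-\frac{\sq}{2\pi k}\,\widehat\Gamma_Y\Ch V,\qquad
\Psi_\cX(\cO\otimes\rho_v)=-\frac{\sq}{2\pi k}\sum_{[g]}\Gamma_g\,\overline{\chi_v(g)}\,\one_g .
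\]
Define $\U$ by $\U\Psi_\cX=\Psi_Y\U_K$. By orthogonality of characters,
\begin{equation}\label{eq:U}
\U\,\one_g=\frac{\widehat\Gamma_Y}{|C(g)|\,\Gamma_g}\sum_{v=0}^l\chi_v(g)\Ch\cR_v .
\end{equation}
We have $\sum_vd_v\chi_v(g)=0$ for $g\neq1$, and $\widehat\Gamma_Y/\Gamma_1=1+O(k^2)$. Hence $\U$ is holomorphic at $k=0$, and
\begin{equation}\label{eq:Uexp}
\U=\U_0+O(k),\qquad \U\one=\one-k\tau_*+O(k^2).
\end{equation}
The reflection formula and Riemann--Roch give Iritani's identity \cite{Ir1}
\begin{equation}\label{eq:euler}
\big(\Psi_\cZ(V)(-k),\Psi_\cZ(V')(k)\big)=\sq^{-1}\chi(V,V').
\end{equation}
Consequently $\U(-k)^*\U(k)=1$, that is, $\U$ is symplectic.

By the Koszul resolution, the character of $\cO_0$ at $g$ is $4\sq^{-1}\sin\pi(f_g-k)\sin\pi(f_g+k)$. The reflection formula then gives
\begin{equation}\label{eq:Delta}
\Psi_\cX(\cO_0\otimes\rho_v)=\Delta\,e_v,\qquad\text{where}\qquad
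\Delta\,\one_g=\frac{2\pi}{\Gamma(f_g+k)\Gamma(1-f_g+k)}\,\one_g .
\end{equation}
We measure growth against the function
\begin{equation}\label{eq:gamma}
\gamma(k)=\frac{2\pi}{\Gamma(\frac14+k)\Gamma(\frac34+k)}=2^{6k+\frac12}\,\frac{\Gamma(1+2k)}{\Gamma(1+4k)} .
\end{equation}
By Stirling's formula, uniformly as $k\to\infty$ in $\RE k\ge0$,
\begin{equation}\label{eq:stirling}
\Delta/\gamma\to1,\qquad \Delta\sim(\re/k)^{2k}R_\cX(k),\qquad
R_\cX(k)\one_g:=\exp\Big(-\sum_{j\ge1}\frac{B_{2j}(f_g)}{j(2j-1)}k^{1-2j}\Big)\one_g ,
\end{equation}
where the $B_{2j}$ are the Bernoulli polynomials. Note that $R_\cX(-k)^*R_\cX(k)=1$.

\subsection{Calibrations and quantisation}\label{sec:calib}
Where the product is semisimple, let $u_0,\dots,u_l$ be canonical coordinates and $\psi_0,\dots,\psi_l$ the normalised idempotents, so that $\rd t\star\psi_v=\psi_v\,\rd u_v$. A \emph{calibration} is a collection of series $r_v=\sum_{m\ge0}r_{v,m}(t)k^{-m}$, with $r_{v,0}=\psi_v$, such that each $\re^{ku_v}r_v$ is formally flat. Thus
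\begin{equation}\label{eq:closed}
\rd t=\sum_v(r_{v,0},\one)\,r_{v,0}\,\rd u_v,\qquad
\rd r_{v,m}=\sum_w(r_{v,m+1},r_{w,0})\,r_{w,0}\;\rd(u_w-u_v).
\end{equation}
Calibrations exist on any simply connected semisimple domain \cite{Gi1}. Multiplying each $r_v$ by a series in $1+k^{-1}\C[\![k^{-1}]\!]$ gives another calibration.

Let $\Omega^{\cZ,t}_{g,n}$ be the Gromov--Witten cohomological field theory of $\cZ$ shifted to $t$. Write $\mathcal A_{\cZ,t}$ for its ancestor potential, and $\mathcal F_1^\cZ$ for the genus-one primary potential. We use three general theorems.
\begin{itemize}
\item[(G1)] \emph{Orbifold quantum Riemann--Roch} \cite{Ts,JK}. The formal Frobenius manifold of $\cX$ has a calibration with $r_v=R_\cX(k)e_v$ at $t=0$.
\item[(G2)] \emph{Teleman's classification} \cite{Te}. If the product is semisimple, there is a calibration with $(r_v(-k),r_w(k))=\delta_{vw}$ such that $\Omega^{\cZ,t}$ is obtained from its degree-zero part by Givental's action of $\sum_mR_m\zeta^m$, where $R_m\psi_v=r_{v,m}$. For $Y$ this is read over an algebraic closure of the fraction field of $\C[\![Q]\!]$.
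\item[(G3)] \emph{Descendents and ancestors} \cite[Sec.~5]{Gi2}. One has $\mathsf Z_\cZ=\re^{\mathcal F^\cZ_1(t)}\widehat{S_\cZ(t)^{-1}}\mathcal A_{\cZ,t}$. On symplectic power series in $z^{-1}$, quantisation respects products. Such a series acts by a triangular change of variables and a quadratic genus-zero term.
\end{itemize}

\section{The quantum connection on the alcove}\label{sec:alcove}

\subsection{Global canonical coordinates}
The pairing is positive definite on $H_\R=\R\one\oplus\bigoplus_{v\ge1}\R\alpha_v$. Points of $H_\R$ will be called \emph{real}, and $|\cdot|$ is the associated Hermitian norm on $H(Y)$. Put
\[
y_v=(\alpha_v,\tau)+2\pi\delta_{v0},\qquad \cM=\{\tau\in H_\R: y_0,\dots,y_l>0\}.
\]
This is the product of $\R\one$ with an open alcove. Its \emph{$v$-th face} is the set of real points where $y_v=0$ and the other $y_w$ are positive.

\begin{lem}\label{lem:global}
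The product is semisimple on $\cM$, and the canonical coordinates give a diffeomorphism $u\colon\cM\to\R^{l+1}$.
\end{lem}
\begin{proof}
For $\tau\in\cM$ the operators $a\star$, $a\in H_\R$, are commuting symmetric operators on a Euclidean space. Hence $(H_\R,\star)\cong\R^{l+1}$. As $\cM$ is convex, $u$ is globally defined and is a local diffeomorphism. It suffices to show that the metric $\sum\rd u_v^2$ is complete, for then $u$ is a covering.

Consider a path $[0,1)\to\cM$ of finite length in this metric. The idempotents $\partial_{u_v}$ are orthogonal and sum to $\one$, so $|\partial_{u_v}|\le|\one|$. The path therefore has finite Euclidean length, and converges in $\overline{\cM}$. Taking traces in \eqref{eq:product} gives
\[
\sum_vu_v=(l+1)\tau_0+4\sum_{\beta>0}\log\sin\frac{(\beta,\tau)}2+\text{const}.
\]
The left side is bounded along the path, so the limit lies on no wall.
\end{proof}

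\subsection{Flat sections near a wall}\label{sec:wall}
Let $k\notin\Q$. Let $p$ be a \emph{generic} point of a wall $y=(\alpha,\tau)-2\pi n=0$, meaning that $p$ lies on no other wall. By \eqref{eq:product}, near $p$,
\begin{equation}\label{eq:residue}
\rd\tau\,\star=4\,\Pi_\alpha\frac{\rd y}y+\text{holomorphic},
\end{equation}
where $\Pi_\alpha$ is the orthogonal projection onto the root $\alpha$. The exponents $0$ and $4k$ do not differ by an integer. So there is a fundamental solution $B(\tau)y^{4k\Pi_\alpha}$ with $B$ holomorphic and $B(p)=1$. This has the following consequences.
\begin{itemize}
\item[(W1)] Every flat section is uniquely $F=h_0+y^{4k}h_1$ with $h_0,h_1$ holomorphic at $p$. Both summands are flat, and $F\mapsto(h_0(p),h_1(p))$ is an isomorphism onto $\alpha^\perp\oplus\C\alpha$.
\item[(W2)] The section $h_0$ is equivariant under reflection in the wall, since the reflection fixes $h_0(p)$.
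\item[(W3)] If $y^{-4k}h_1'$ is flat for $-k$, its pairing with $F$ is $(h_1'(p),h_1(p))$.
\item[(W4)] Along the wall, $h_1=\kappa\alpha$ with $\rd\kappa=k\eta\kappa$. The form $\eta(a)=\frac12(a\star\alpha,\alpha)$ does not depend on $k$.
\end{itemize}

\begin{defn}
A family of flat sections $F(k)$ is \emph{recessive at $p$ in the direction $\alpha$} if there is $c\in\C$ such that $h_0=0$ and $h_1(p)=\re^{ck}\gamma(k)\,\alpha/\sqrt2$ for all $k\notin\Q$.
\end{defn}

This property does not depend on the branch of $y^{4k}$ or on the local equation of the wall. It is unchanged if $F$ is multiplied by a power of $\sq$. By (W4), it propagates along paths of generic points of the wall.

All real points lie in the closure of $\cT$. A flat section on $\cT$ therefore extends canonically to each real point off the walls. At a generic real point $p$ of a wall of the positive root $\beta$, it extends to a half-ball $B_p=\{|\tau-p|<\epsilon,\ \IM(\beta,\tau)>0\}$. We always use these extensions.

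\section{The flat sections of the simple sheaves}\label{sec:simple}

For $V\in K(Y)$ put $F_V=S_Y\Psi_Y(V)$, and write $F_v=F_{\Sigma_v}$. These sections are meromorphic in $k$. By \eqref{eq:S}, for a line bundle $L$,
\begin{equation}\label{eq:shift}
F_{V\otimes L}(\tau)=F_V\big(\tau-2\pi\ri\,c_1(L)\big).
\end{equation}
By \eqref{eq:euler} and the Koszul resolution,
\begin{equation}\label{eq:gram}
\big(F_v(-k),F_w(k)\big)=2\cos(2\pi k)\,\delta_{vw}-A_{vw}.
\end{equation}

\subsection{The exceptional curves}

\begin{prop}\label{prop:curve}
For $v\ge1$, the section $F_v$ is recessive in the direction $\alpha_v$ at every generic real point of the wall $y_v=0$.
\end{prop}
\begin{proof}
Write $\iota\colon E=E_v\to Y$, $Q=Q_v$ and $Q'=(Q_w)_{w\neq v}$. Let $\xi=\frac12c_1(TE)$. Then $\int_E\xi=1$ and $\xi^2=b^2$, where $\pm2b\in\Z$ are the weights of $TE$ at fixed points. The normal bundle has first Chern class $2-2\xi$, and $\iota^*\tau=\tau_v\xi+\ell(\tau)$ for a linear form $\ell$ with rational coefficients.

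Let $V=\cO_E(-1)$, linearised so that its first Chern class on $E$ is $-\xi$. Grothendieck--Riemann--Roch gives $\Ch V=-2\ri\,\sq^{-1}\iota_*\big(\sin(\pi k(2-2\xi))/(2-2\xi)\big)$. By the reflection formula,
\[
F_V=\re^{k\ell(\tau)}\widetilde F,\qquad
\widetilde F=\ri\,P\,\iota_*\Big(Q^{k\xi}\frac{\Gamma(1-2k\xi)}{\Gamma(1+2k-2k\xi)}\Big).
\]
The function $\widetilde F$ is holomorphic in $Q'$ near $0$.

\emph{Step 1: $Q'=0$.} Here $a\star a'=a\cup a'+\frac{2Q}{1-Q}(\int_Ea)(\int_Ea')[E]$. So $\widetilde F=\ri\,\iota_*\sigma$, where, with $\vartheta=Q\partial_Q$,
\[
\vartheta\sigma=k\xi\sigma+\frac{4kQ}{1-Q}\int_E(1-\xi)\sigma,\qquad
\sigma=(1+O(Q))\,Q^{k\xi}\frac{\Gamma(1-2k\xi)}{\Gamma(1+2k-2k\xi)} .
\]
Put $\varphi=\int_E\sigma$. Then $\sigma=k^{-1}\vartheta\varphi+\varphi\xi$, and $\varphi$ solves the hypergeometric equation
\[
(\vartheta^2-k^2b^2)\varphi=Q\big((\vartheta-2k)^2-k^2b^2\big)\varphi .
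\]
For $b\ne0$, localisation and then Gauss's connection formula give
\begin{align*}
\varphi&=-k\sum_\pm\frac{\Gamma(\mp2kb)}{\Gamma(1+2k\mp2kb)}\,Q^{\pm kb}(1+O(Q))\\
&=-\frac{k\,\Gamma(1+2k)}{\Gamma(2+4k)}\,Q^{kb}(1-Q)^{1+4k}\,{}_2F_1(1+2k,1+2k+2kb;2+4k;1-Q).
\end{align*}
The last expression is also valid for $b=0$, because $\sigma$ depends continuously on the parameter $b$ there. Hence $\sigma$ is $(1-Q)^{4k}$ times a function holomorphic at $Q=1$, with value $\Gamma(1+2k)/\Gamma(1+4k)$.

\emph{Step 2: $Q'$ small.} The equation for $\widetilde F$ in the variable $Q$ depends holomorphically on $Q'$. After continuation along $0<Q<1$ we can thus write $\widetilde F=h_0+(1-Q)^{4k}h_1$, with $h_0,h_1$ holomorphic near $(Q,Q')=(1,0)$. By Step 1 and \eqref{eq:gamma},
\[
h_0|_{Q'=0}=0,\qquad h_1(1,0)=-2^{-6k}\gamma(k)\,\alpha_v/\sqrt2 .
\]
Suppose that $h_0\ne0$. Let $a(Q)\prod_wQ_w^{m_w}$ be a non-zero term of lowest degree in $Q'$, and choose $w\neq v$ with $m_w>0$. The section $\re^{k\ell}h_0$ is flat, and $\phi_w\star=\phi_w\cup$ at $Q'=0$. Hence
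\[
\big(m_w+k\ell(\phi_w)\big)a=k\,\phi_w\cup a .
\]
This is impossible for $k\notin\Q$, so $h_0=0$.

On $Q=1$ we have $\rd h_1=k(\eta-\rd\ell)h_1$ by (W4). As $h_1(1,0)\ne0$, the form $\eta-\rd\ell$ is holomorphic at $Q'=0$. So $h_1(1,Q')=\re^{kc(Q')}h_1(1,0)$ with $c$ independent of $k$. By \eqref{eq:KV}, $F_v$ is therefore recessive in the direction $\alpha_v$ at a point with $y_v=0$ and $Q'$ small. The segment from this point to any generic real point of the wall consists of generic points in the closure of $\cT$, and recessiveness propagates along it.
\end{proof}

\subsection{The fundamental cycle}

\begin{prop}\label{prop:zero}
The section $F_0$ is recessive in the direction $\alpha_0$ on the $0$-th face of $\cM$.
\end{prop}
\begin{proof}
Let $\Phi=F_{\cO_Y}$. For $v\geq1$ we have $\chi(\cO_Y,\Sigma_v)=0$. By \eqref{eq:euler}, (W3) and Proposition \ref{prop:curve}, $\Phi$ is holomorphic across the $v$-th face. By (W2) it is equivariant under the reflection in that face. Crossing one face at a time, we obtain
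\begin{equation}\label{eq:Winv}
\Phi(\sw\tau)=\sw\Phi(\tau)\qquad(\sw\in W,\ \tau\in W\cM).
\end{equation}

Let $p$ lie on the $0$-th face, and choose $\sw\in W$ with $\sw\theta=\alpha_1$. The points $p$ and $p-2\pi\theta=s_\theta p$ lie on faces of $\cM$ and $s_\theta\cM$. Since $\theta$ and $\alpha_1$ are both positive, $\sw$ maps the half-balls at these two points to the half-balls at their images. So \eqref{eq:Winv} continues analytically to both half-balls. By \eqref{eq:KV} and \eqref{eq:shift}, for $\tau\in B_p$ and up to powers of $\sq$,
\[
\sw F_0(\tau)=\sw\Phi(\tau)-\sw\Phi(\tau-2\pi\theta)=\Phi(\sw\tau)-\Phi(\sw\tau-2\pi\alpha_1)
=F_{\cO_{E_1}}(\sw\tau)=-F_1(\sw\tau-2\pi\ri\phi_1).
\]
The point $\sw p-2\pi\ri\phi_1$ is a generic real point of the wall $y_1=0$. By Proposition \ref{prop:curve}, $F_0$ is recessive at $p$ in the direction $-\sw^{-1}\alpha_1=\alpha_0$.
\end{proof}

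\subsection{The energy estimate}

\begin{prop}\label{prop:estimate}
One can choose the order and additive constants of the real coordinates $u_v$, the signs of the $\psi_v$, and a number $c\in\R$ so that the following holds. For every $\tau\in\cM$ and every $v$, the vector
\[
N_v(\tau,k)=\frac{F_v(\tau,k)}{\gamma(k)\,\re^{k(u_v(\tau)+\ri c)}}
\]
has no pole in $\RE k\ge0$, satisfies $|N_v|\le1$ there, and tends to $\psi_v(\tau)$ as $\RE k\to\infty$.
\end{prop}
\begin{proof}
Fix $v$ and a point $p$ of the $v$-th face. Consider the ray $p+s\alpha_v$ for small $s>0$, and write a dot for $\rd/\rd s$. By \eqref{eq:residue}, the symmetric operator $s\,\alpha_v\star$ is analytic at $s=0$, with value $4\Pi_{\alpha_v}$. The eigenvalue $4$ is simple. Hence there is an index $j=j(v)$ such that
\[
\dot u_j=4/s+O(1),\qquad \dot u_m=O(1)\quad(m\ne j),
\]
and $\psi_j$ is analytic at $s=0$, with value $\alpha_v/\sqrt2$ for a suitable choice of sign. By Propositions \ref{prop:curve} and \ref{prop:zero}, there is $c_v\in\C$ such that, for all $k\notin\Q$,
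\[
N:=\frac{F_v}{\gamma\,\re^{k(u_j+c_v)}}\longrightarrow\frac{\alpha_v}{\sqrt2}\qquad(s\to0).
\]

Let $\tau\in\cM$. The differences $u_j-u_m$, $m\ne j$, tend to $-\infty$ at $p$. Follow the ray for a time so short that they all stay below their values at $\tau$. Then go to $\tau$ along a straight segment in the coordinates $u$, which is possible by Lemma \ref{lem:global}. On the resulting path $\dot\psi_j$ is bounded, and $\dot u_j-\dot u_m\ge\delta$ for all $m\neq j$ and some $\delta>0$. Flatness reads
\[
\dot N=-k\sum_m(\dot u_j-\dot u_m)(N,\psi_m)\psi_m .
\]
Let $N^\perp$ be the component of $N$ orthogonal to $\psi_j$. For $\RE k\ge0$ we get
\[
\frac{\rd}{\rd s}|N|^2\le-2\delta\,\RE k\;|N^\perp|^2,\qquad \frac{\rd}{\rd s}(N,\psi_j)=(N^\perp,\dot\psi_j).
\]
The first relation gives $|N|\le1$ and $2\delta\RE k\int|N^\perp|^2\rd s\le1$. The second then gives, by Cauchy--Schwarz, $(N,\psi_j)=1+O((\RE k)^{-1/2})$ at $\tau$. Since $N(\tau)$ is meromorphic in $k$, these bounds extend to rational $k$. Together they show that $N(\tau)\to\psi_j(\tau)$.

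Next, the map $v\mapsto j(v)$ is injective. Indeed, suppose that $j(w)=j(v)$, and take $k>0$ irrational. The bound just proved shows that $F_w\to0$ along the ray at $p$. By (W1), $F_w$ is then a multiple of $F_v$. The matrix \eqref{eq:gram} is invertible for $k\notin\Q$, so $w=v$. We may thus assume that $j(v)=v$.

Finally, let $k$ be real and irrational. The equation is then real on $\cM$, so $\re^{-kc_v}F_v$ is real by (W1). For adjacent $v$ and $w$ the pairing \eqref{eq:gram} is real and non-zero, so $\re^{k(c_w-c_v)}$ is real. As this holds for all such $k$, we have $\IM c_v=\IM c_w$. The McKay graph is connected, so $c=\IM c_v$ does not depend on $v$. It remains to absorb $\RE c_v$ into $u_v$.
\end{proof}

\section{The integral quantum McKay correspondence}\label{sec:integral}

\subsection{The connection matrix}

\begin{thm}\label{thm:connection}
We have $S_Y(\tau_*)\,\U=\U_0$. Moreover, in Proposition \ref{prop:estimate}, $c=0$ and $u(\tau_*)=0$.
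\end{thm}
\begin{proof}
By Lemma \ref{lem:global} there is $\tau'\in\cM$ with $u(\tau')=0$. Put $\tau^\circ=\tau'-\ri c\one$ and
\[
\sT(k)=S_Y(\tau^\circ,k)\,\U(k).
\]
This function is meromorphic in $k$, holomorphic at $0$, and satisfies $\sT(-k)^*\sT(k)=1$. By \eqref{eq:Delta},
\[
\sT\,\Delta e_v=F_v(\tau^\circ)=\gamma\,N_v(\tau').
\]
The operator $\gamma\Delta^{-1}$ is holomorphic on $\RE k\ge0$ away from $0$, and tends to $1$ at infinity. By Proposition \ref{prop:estimate}, $\sT$ is therefore holomorphic and bounded on $\RE k\ge0$, and tends to an isometry as $\RE k\to\infty$.

We claim that $D=\det\sT$, computed in orthonormal bases, is constant. The Wronskian formula and \eqref{eq:S} give $\det S_Y(\tau^\circ,k)=\re^{c'k}$ for some $c'$. Write \eqref{eq:U} in a basis of the cohomology of the fixed locus of $Y$, in which $\widehat\Gamma_Y\cup$ is triangular. We see that $D$ is the product of $\re^{c'k}$, a power of $k$, a Laurent polynomial in $\sq$, and factors $\Gamma(a-mk)^{\pm1}$ with $0<a\le1$ and $m\in\Z$. Hence $D(k+1)/D(k)$ is a rational function without zeros or poles in $\RE k>0$.

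A zero $k_0$ of $D$ with $\RE k_0>0$ would thus give zeros at all $k_0+n$, $n\geq0$. This is impossible, since $D$ has a non-zero limit as $\RE k\to\infty$. From $D(k)D(-k)=1$ we conclude that $D$ is entire and has no zeros. The rational function $D(k+1)/D(k)$ is then constant, and equals its limit $1$. So $D(k)=\lim_nD(k+n)$ is constant, as claimed.

By Cramer's rule, $\sT(-k)=(\sT(k)^*)^{-1}$ is also holomorphic and bounded on $\RE k\ge0$. By Liouville's theorem $\sT$ is constant, and $\sT=\sT(0)=\U_0$. Finally, \eqref{eq:S} and \eqref{eq:Uexp} give
\[
\one=\sT\one=\one+k(\tau^\circ-\tau_*)+O(k^2).
\]
Hence $\tau^\circ=\tau_*$. This point is real, so $c=0$ and $\tau'=\tau_*$.
\end{proof}

\subsection{The Lagrangian cones}
In type D, the first assertion of the next theorem is the main result of \cite{Hu1}.

\begin{thm}\label{thm:genus0}
The map $x\mapsto\tau=\tau_*+\U_0x$ identifies the quantum cohomology of $\cX$ with that of $Y$ near $\tau_*$, as Frobenius manifolds. Moreover
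\begin{equation}\label{eq:SU}
S_Y(\tau)\,\U=\U_0\,S_\cX(x),
\end{equation}
and hence $\U(\LL_\cX)=\LL_Y$.
\end{thm}
\begin{proof}
By Theorem \ref{thm:connection}, $N_v(\tau_*)=\U_0\Delta e_v/\gamma$. By \eqref{eq:stirling} we get $\psi_v(\tau_*)=\U_0e_v$, and the expansion of $N_v(\tau_*)$ as $k\to+\infty$ is an invertible scalar series times $\U_0R_\cX(k)e_v$.

Choose a calibration $(r_w)$ on $\cM$. For $v\neq w$ and $n\ge1$, put
\[
\Lambda=\sum_{m\le n}(-k)^{-m}(r_{w,m},N_v).
\]
Consider the segment $-1\le u_v\le0$ on which the other canonical coordinates vanish. There, as $k\to+\infty$, the function $\Lambda$ is bounded and flatness gives $\partial_{u_v}\Lambda=-k\Lambda+O(k^{-n})$. Integrating, we find $\Lambda(\tau_*)=O(k^{-n})$. As $n$ is arbitrary,
\[
\big(r_w(\tau_*,-k),\,\U_0R_\cX(k)e_v\big)=0\qquad(v\ne w).
\]
Since $R_\cX(-k)^*R_\cX(k)=1$, we can rescale each $r_w$ by a constant series so that $r_w(\tau_*,k)=\U_0R_\cX(k)e_w$.

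Under $\U_0$, this calibration and the calibration of $\cX$ in (G1) have the same value at $u=0$. The system \eqref{eq:closed} expresses every derivative of $t$ and of the $r_{v,m}$ with respect to $u$ as a polynomial in the $r_{w,m'}$. It therefore determines their Taylor series from their values at $u=0$. Hence $\tau(u)=\tau_*+\U_0x(u)$. This affine isometry matches the idempotents $\partial_{u_v}$, so it matches the products.

The two sides of \eqref{eq:SU} now solve the same differential equation in $x$, and they agree at $x=0$ by Theorem \ref{thm:connection}. Finally, $\U S_\cX(x)^{-1}=S_Y(\tau)^{-1}\U_0$ identifies the rulings of the two cones.
\end{proof}

\section{The higher-genus correspondence}\label{sec:higher}

From now on $g$ is the genus, $\mathbb E$ is the Hodge bundle, $\lambda_j=c_j(\mathbb E)$, and degrees are complex degrees. Genus zero determines the calibration in (G2) only up to constants. We fix these by computing one class in each genus.

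\subsection{A vanishing lemma}

\begin{lem}\label{lem:vanishing}
Let $\mathcal K$ be a component of the stack of twisted stable maps to $BG$ whose covers $C$ have non-trivial monodromy. Let $\mathbb V$ be the bundle with fibres $(H^1(C,\cO)\otimes\C^2)^G$. If its rank $r$ is positive, then $c_r(\mathbb V)=0$ in $H^{2r}(\mathcal K;\Q)$.
\end{lem}
\begin{proof}
We may pull back to a smooth projective variety which is generically finite over $\mathcal K$, and on which the singular covers lie over a simple normal crossings divisor. The curves $C$ are nodal, so the local system $(H^1(C,\C)\otimes\C^2)^G$ has unipotent local monodromy. Let $\mathbb H$ be its canonical extension.

The intersection form and the symplectic form of $\C^2$ are both alternating. Their product is a flat, non-degenerate, \emph{symmetric} form on $\mathbb H$. The Hodge filtration gives a maximal isotropic subbundle with quotient $\mathbb V$. In particular the monodromy lies in $\mathrm{SO}(2r)$, and the Hodge star gives a flat splitting $\Lambda^r\mathbb H=\Lambda^+\oplus\Lambda^-$.

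A bundle which has a logarithmic connection with nilpotent residues has vanishing rational Chern classes \cite[App.~B]{EV}. This applies to $\Lambda^\pm$. With $x_1,\dots,x_r$ the Chern roots of $\mathbb V$, the characters of $\Lambda^\pm$ give
\[
0=\ch\Lambda^+-\ch\Lambda^-=\pm\prod_{j=1}^r(\re^{x_j}-\re^{-x_j})=\pm2^rc_r(\mathbb V)+\text{higher terms}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:class}
For $\cZ\in\{\cX,Y\}$ and $g\ge1$, the part of $\Omega^{\cZ,t}_{g,1}(a)$ of degree $2g-1$ is $-2(a,\one)\lambda_g\lambda_{g-1}$.
\end{lem}
\begin{proof}
Shifts along $\one$ do not change $\Omega$, so we may take $t\perp\one$. Constant maps with trivial monodromy contribute $\int_\cZ a\,e(\mathbb E^\vee\otimes T\cZ)$. Since $c_1(T\cZ)=2$, its part of degree $2g-1$ is the stated class.

The remaining components of the moduli spaces are proper. If we restore $\nu$, their contributions are therefore polynomial in $\nu$. By the dimension formula, they have total degree $2g-2$ for $a=\one$, and $2g-1$ for $a$ a divisor or a twisted class. In the first case there is no term of degree $2g-1$. In the second case that term is the non-equivariant limit. For $Y$ this limit vanishes, because the symplectic form gives a surjective cosection of the obstruction sheaf in non-zero degree \cite{KL}. For $\cX$ the non-equivariant virtual class with $n\geq1$ twisted markings is the top Chern class of $\mathbb V$, which has rank $2g-2+n>0$. It vanishes by Lemma \ref{lem:vanishing}.
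\end{proof}

\subsection{Reconstruction}

\begin{thm}\label{thm:allgenus}
The classes $\Omega^{Y,\tau}_{g,n}$ are rational functions of $Q$, regular on $\cM$. For $\tau=\tau_*+\U_0x$ they correspond under $\U_0$ to $\Omega^{\cX,x}_{g,n}$. Consequently $\mathsf Z_Y=\widehat\U\,\mathsf Z_\cX$.
\end{thm}
\begin{proof}
By Lemma \ref{lem:global} the product of $Y$ is generically semisimple, so (G2) applies to both targets. We show by induction on $m$ that the entries $R_m^{wv}=(r_{v,m},\psi_w)$ are given by the same formulas for $\cX$ and $Y$. These formulas are polynomial in the $\psi_v$, their derivatives, and the $(\psi_v,\one)^{-1}$.

For $w\ne v$, \eqref{eq:closed} gives $R_m^{wv}=(\partial_{u_w}r_{v,m-1},\psi_w)$. For even $m$, the condition $(r_v(-k),r_v(k))=1$ gives $R_m^{vv}$ in terms of $R_1,\dots,R_{m-1}$.

Let $m=2g-1$. In Givental's graph sum each $R_j$ comes with cohomological degree $j$. The part of $\Omega_{g,1}(\psi_v)$ of degree $m$ is therefore a term linear in $R_m$ plus a polynomial in $R_1,\dots,R_{m-1}$. By Mumford's formula for $\ch\mathbb E$ \cite{Mu}, the diagonal of $R_m$ contributes
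\[
\frac{(2g)!}{B_{2g}}\,R_m^{vv}\,(\psi_v,\one)^{1-2g}\,\ch_{2g-1}(\mathbb E).
\]
The class $\ch_{2g-1}(\mathbb E)$ is a non-zero multiple of $\lambda_g\lambda_{g-1}$, which does not vanish on $\overline M_{g,1}$ \cite{Fa}. So Lemma \ref{lem:class} determines $R_m^{vv}$, and the induction is complete.

Hence each $\Omega_{g,n}$ is given by one formula of the same kind for both targets. For $Y$ it is an algebraic function of $Q$, regular wherever the product is regular and semisimple. It does not depend on the order or the signs of the $\psi_v$, so it is rational. By Theorem \ref{thm:genus0}, its expansion at $\tau_*$ is $\Omega^{\cX,x}_{g,n}$.

In particular the ancestor potentials correspond under $\U_0$. Lemma \ref{lem:class} with $g=1$ gives $\mathcal F_1^\cZ(t)=-(t,\one)/12$ for both targets, and $(\tau_*,\one)=0$. The last assertion now follows from (G3) and \eqref{eq:SU}.
\end{proof}

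\section{The Gromov--Witten/Donaldson--Thomas correspondence}\label{sec:gwdt}

Let $\cX_3=\cX\times\C$ and $Y_3=Y\times\C$, with weight $-2\nu$ on $\C$. The extra factor multiplies both cohomological field theories by the same class $e(\mathbb E^\vee\otimes\C)/(-2\nu)$, and leaves $S_\cZ$ unchanged. So Theorem \ref{thm:allgenus} holds for $\cX_3$ and $Y_3$.

We now take $G$ of type $\mathrm D_l$ and follow \cite[Sec.~7]{BM}. Let $\varepsilon$ be the genus parameter. Let $\mathrm{GW}'_{\cX_3}(x,\varepsilon)$ be the primary partition function, for $x\perp\one$, divided by its value at $x=0$. Let $\mathrm{GW}'_{Y_3}(Q,\varepsilon)$ be that of $Y_3$ with the degree-zero terms removed. Write $\doteq$ for equality, genus by genus and after analytic continuation, up to classical terms. These are polynomials in $x$ in genus zero, linear terms in genus one, and a factor depending only on $\varepsilon$.

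Let $\mathrm{DT}_{\cX_3}(q,Q)$ be the Behrend-weighted count of zero-dimensional substacks. Here $q$ records the class of a non-stacky point, and $Q_v$ that of a stacky point with representation $\rho_v$. Let $M(q)=\prod_{n\geq1}(1-q^n)^{-n}$.

\begin{cor}\label{cor:gwdt}
Put $q=-\re^{\ri\varepsilon}$ and $Q_v=\re^{\tau_v}$, where $\tau=\tau_*+\U_0x$. Then
\[
\mathrm{DT}_{\cX_3}(q,Q)\doteq M(-q)^{l+1}\,\mathrm{GW}'_{\cX_3}(x,\varepsilon)^2 .
\]
\end{cor}
\begin{proof}
Let $\mathrm{PT}_{Y_3}$ be the stable-pairs series. The crepant resolution theorem of \cite[Cor.~2.8]{Ca} and the DT/PT correspondence \cite{Br} give
\[
\mathrm{DT}_{\cX_3}(q,Q)=M(-q)^{l+1}\,\mathrm{PT}_{Y_3}(q,Q)\,\mathrm{PT}_{Y_3}(q,Q^{-1}).
\]
By \cite{Pa,Mo}, there are constants $c_g$ such that
\[
\log\mathrm{PT}_{Y_3}(-\re^{\ri\varepsilon},Q)=\log\mathrm{GW}'_{Y_3}(Q,\varepsilon)=\sum_{g\ge0}c_g\,\varepsilon^{2g-2}\sum_{\beta>0}\mathrm{Li}_{3-2g}(Q^\beta).
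\]
By the inversion formula for polylogarithms, replacing $Q$ by $Q^{-1}$ changes only classical terms. Finally, $\mathrm{GW}'_{Y_3}\doteq\mathrm{GW}'_{\cX_3}$ by Theorem \ref{thm:allgenus} for the threefolds.
\end{proof}

\end{document}
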